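\documentclass[12pt,reqno]{amsart}
\usepackage{amsfonts,amssymb}

\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\newtheorem{Corollary}{Corollary}
\theoremstyle{remark}
\newtheorem{Example}{Example}

\newcommand\dfn{\bf}
\newcommand\PP{{\mathbb P}}
\newcommand\Sol{\operatorname{Sol}}
\newcommand\Sym{\operatorname{Sym}}
\newcommand\cA{{\mathcal A}}
\newcommand\cB{{\mathcal B}}
\newcommand\cP{{\mathcal P}}
\newcommand\cQ{{\mathcal Q}}
\newcommand\cT{{\mathcal T}}
\newcommand\cX{{\mathcal X}}

\begin{document}
\pagestyle{plain}

\title{Galois groups of simple Schubert problems are generalized wreath products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  A Schubert problem on a flag variety $G/B$ is {\em simple} if all but two
  of its conditions are divisors. We determine the Galois group of every
  simple Schubert problem when $G$ is simply laced. It is a generalized wreath
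  product of symmetric groups, over a poset that can be read off from a
  Bruhat interval. In particular it is either imprimitive or the full
  symmetric group. The same holds in the other Lie types, under a
  restriction involving one node of the Dynkin diagram.

  The main step is a uniform position theorem for arbitrary curves in $G/P$,
  in which the only hyperplanes allowed are those that cut out Schubert divisors.
\end{abstract}

\maketitle

{\small \tableofcontents}

Let $G$ be a simply connected complex semisimple group, with opposite Borel
subgroups $B,B_-$ and Schubert varieties $X_w=\overline{BwB}/B$ and
$X^u=\overline{B_-uB}/B$. Each node $k$ of the Dynkin diagram gives a
simple root $\alpha_k$, a fundamental representation $V_k$ of highest weight
$\omega_k$, and a projection
$$ \pi_k: G/B\to Y_k:=G/P_k\subseteq \PP(V_k). $$
Let $Y_k^\vee\subseteq\PP(V_k^*)$ be the closed orbit. The hyperplanes $F^\perp$
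with $F\in Y_k^\vee$ cut out the translates of the Schubert divisor of $Y_k$.
Dually, each $E\in Y_k$ gives a Schubert divisor
$$ D_E:=\{F\in Y_k^\vee : \langle F,E\rangle=0\}. $$

A {\dfn simple Schubert problem} is given by Weyl group elements $u\leq w$ and
integers $d_k\geq0$ with sum $\ell(w)-\ell(u)$. It asks for the points of $G/B$
that lie on general translates of $X^u$, of $X_w$, and of $d_k$ Schubert
divisors pulled back from each $Y_k$. Its {\dfn Galois group} is the
monodromy group of the solutions as the translates vary. Problems on a
partial flag variety $G/P$ are included, by taking $u$ and $w$ minimal in their cosets.

General translates of $X^u$ and $X_w$ can be moved back to standard position
by an element of $G$, which is unique up to a connected group. So the Galois
group does not change if we fix the {\dfn Richardson variety}
$X^u\cap X_w$ and move only the divisors. Throughout, ``general'' means
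belonging to a suitable dense Zariski open set.

\subsection{Cohomology: two or three hyperplane sections}

In this subsection and the next we fix a node $k$, drop it from the notation,
and put $n=\dim Y=\dim Y^\vee$. Call $k$ {\dfn mild} if no simple root adjacent
to $\alpha_k$ is shorter than $\alpha_k$. In types $A,D,E$ every node is mild. In
types $B,C,F,G$ exactly one node is not, namely the long end of the multiple
edge.

Let $h\in H^2(Y^\vee)$ be the hyperplane class.

\begin{Lemma}\label{lem:coeffs}
  If $k$ is mild, then the coefficients of $h^2$ in the Schubert basis are at
  most $1$, and those of $h^3$ are at most $2$.
\end{Lemma}

\begin{proof}
  A diagram automorphism identifies $Y^\vee$ with $G/P_k$. Write
  $a_{ij}=|\langle\alpha_i,\alpha_j^\vee\rangle|$, so that $a_{kj}=1$ for each
  neighbor $j$ of $k$. By Chevalley's formula, the coefficient of the class
  indexed by $v$ in $h^{\ell(v)}$ is a sum over saturated chains from $1$ to $v$ of
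  minimal coset representatives. A step from $v'$ to $v's_\beta$ contributes
  the factor $\langle\omega_k,\beta^\vee\rangle$.

  The representatives of length $2$ are the $s_js_k$ with $j$ adjacent to $k$,
  and each has coefficient $a_{kj}=1$. Those of length $3$ have the form
  $s_ls_js_k$, and there are three cases.
  \begin{enumerate}
  \item If $l$ is another neighbor of $k$, there are two chains, each of weight $1$.
  \item If $l\neq k$ is a neighbor of $j$, there is one chain, of weight
    $a_{kj}a_{jl}$. This is at most $2$, because the component of the diagram has at least three nodes.
  \item If $l=k$, there is one chain, of weight $a_{jk}-1\leq2$.\qedhere
  \end{enumerate}
\end{proof}

We will use a theorem of Brion \cite[Theorem 1]{BrionMF}: an irreducible
subvariety of $G/P$ is normal if all the coefficients of its class in the Schubert
basis are $0$ or $1$.

\begin{Proposition}\label{prop:sections}
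  Let $a,b\in V$ be linearly independent, and let $\Lambda\subseteq Y^\vee$ be
  the subscheme $a=b=0$. Then $\Lambda$ has pure codimension $2$ (and is empty if
  $n=1$). If $k$ is mild, the following hold as well.
  \begin{enumerate}
  \item $\Lambda$ is reduced, and its components have distinct cohomology classes.
  \item The singular locus of $\Lambda$ has dimension at most $n-3$. Any
    component of it of dimension $n-3$ lies in two components of $\Lambda$.
  \item If $n\geq2$, any $c\in V$ vanishing on $\Lambda$ is in the span of $a$ and $b$.
  \item For nonzero $c\in V$, the set $a=b=c=0$ does not have three components of
    codimension $3$ with the same class.
  \end{enumerate}
\end{Proposition}

\begin{proof}
  The class $h$ generates the Picard group, so every hyperplane section is
  reduced and irreducible. The sections $a=0$ and $b=0$ are distinct, so
  $\Lambda$ is a complete intersection of class $h^2$.

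  The class of a subvariety is a nonzero combination of Schubert classes with
  nonnegative integer coefficients. By Lemma \ref{lem:coeffs}, therefore, the components of
  $\Lambda$ have multiplicity $1$ and distinct classes, and Brion's theorem
  shows that they are normal. A generically reduced complete intersection is
  reduced. This gives (1). It also gives (2), since a normal variety is smooth in codimension $1$.

  Part (3) follows from the Koszul resolution of the ideal sheaf of $\Lambda$,
  because $H^1(Y^\vee,{\mathcal O}(-1))=0$ for $n\geq2$.

  On a homogeneous variety, an intersection product is the sum of the proper
  components of the intersection, with positive multiplicities, and an
  effective cycle \cite[Theorem 12.2]{Fulton}. Three components as in (4)
  would therefore give $h^3$ a coefficient of at least $3$.
\end{proof}

Theorem \ref{thm:uniform} will use these facts to compute the monodromy of
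one Schubert divisor moving against a fixed curve. Theorem \ref{thm:blocks}
describes the partitions that the solution set of a simple Schubert problem
inherits from its subproblems. The main result, Theorem \ref{thm:main}, says
that every permutation respecting these partitions belongs to the Galois group.

\subsection{Geometry: curves in uniform position}

Harris's uniform position theorem \cite{Harris,ACGH} says that the hyperplane
sections of an irreducible projective curve have full symmetric monodromy.
He proves that the group is doubly transitive and contains a
transposition, and we follow this plan. Both halves need new arguments
when the hyperplanes are confined to $Y^\vee$. For instance, the family
$D_E\cap D_{E'}$ of allowed hyperplanes through two points can be reducible.

We begin with a Bertini theorem, which holds at every node.

\begin{Lemma}\label{lem:bertini}
  Let $f:W\to Y$ be a morphism from an irreducible projective variety, with
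  $\dim f(W)\geq2$. Then $f^{-1}(F^\perp)$ is irreducible for general $F\in Y^\vee$.
\end{Lemma}

\begin{proof}
  For general $F$, no component of the divisor $f^{-1}(F^\perp)$ lies in a given
  proper closed subset of $W$. So we may resolve singularities and assume that $W$ is
  smooth. Schubert divisors are normal, so by Kleiman's transversality
  theorem \cite{Kleiman} the hypersurface $f^{-1}(F^\perp)$ is smooth in
  codimension $1$, and hence normal. It is connected because $\dim f(W)\geq2$
  \cite[Theorem 3.3.3]{Lazarsfeld}.
\end{proof}

For $W\subseteq Y$, write $W^\perp:=\{F\in Y^\vee: W\subseteq F^\perp\}$. If $W$ has more
than one point, then $W^\perp$ has codimension at least $2$.

\begin{Proposition}\label{prop:pairs}
  Let $k$ be mild, and let $W\subseteq Y$ be an irreducible closed subvariety of
  positive dimension. For general $(E,E')\in W\times W$, at most one component of
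  $D_E\cap D_{E'}$ is not contained in $W^\perp$.

  If $W$ is a curve, then the monodromy group of $W\cap F^\perp$, for $F\in Y^\vee$, is
  transitive on ordered pairs of distinct points.
\end{Proposition}

\begin{proof}
  Consider
  $$ \cP:=\{(E,E',F) : F\notin W^\perp,\ \ E,E'\in W\cap F^\perp,\ \ E\neq E'\}, $$
  and let $\cP_1,\ldots,\cP_p$ be its components that dominate $W\times W$. Each has
  dimension $2\dim W+n-2$. The components of a general fiber of
  $\cP_i\to W\times W$ are permuted transitively by monodromy, so their closures
  have the same class. By Proposition \ref{prop:sections}(1) there is only one
  such component, and its class determines $i$. So the first claim is that $p\leq1$.

  The fibers of $\cP\to Y^\vee$ have dimension at most $2\dim W-2$. Hence each
  $\cP_i$ dominates $Y^\vee$, and its general fiber is a union of components of the
  fiber of $\cP$. If $\dim W\geq2$, that fiber is irreducible by
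  Lemma \ref{lem:bertini}, so $p\leq1$.

  Now let $W$ be a curve. The part of $\cP$ over a proper closed subset of
  $W\times W$ has dimension at most $1+(n-2)$, so it does not dominate $Y^\vee$.
  The $\cP_i$ therefore correspond to the monodromy orbits on ordered pairs, and
  the second claim is also that $p\leq1$.

  Take $F$ general. For any two points $E,E'$ of $W\cap F^\perp$, exactly one
  component of $D_E\cap D_{E'}$ passes through $F$. Call its class the
  {\dfn color} of the edge $\{E,E'\}$. This colors the complete graph on
  $W\cap F^\perp$, and all $p$ colors occur. Suppose that $p\geq2$. Then some
  triangle is not monochromatic. So the variety of all triangles $(E,E',E'',F)$
  has a component $\cT$, of dimension $n$ and dominating $Y^\vee$, whose general
  member has a fixed nonconstant triple of colors.

  For such a member, $F$ lies on no codimension $2$ component of
  $D_E\cap D_{E'}\cap D_{E''}$. Indeed, such a component would be the component through
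  $F$ of each of the three pairwise intersections, and the three colors would agree.
  So the general fiber of $\cT\to W^3$ has dimension at most $n-3$. It follows that $\cT$
  dominates $W^3$, and that for a general triple it supplies a codimension $3$
  component of $D_E\cap D_{E'}\cap D_{E''}$. The class of this component does not
  depend on the triple.

  Now permute the three points. The images of $\cT$ supply components of the
  same class, whose general points carry the permuted triples of colors. A nonconstant
  triple has at least three distinct permutations. So for a general
  $(E,E',E'')$ we find three distinct components with the same class. This
  contradicts Proposition \ref{prop:sections}(4).
\end{proof}

We will have to move one divisor against several curves at once. Let
$C,C'\subseteq Y$ be irreducible curves. Say that $C'$ is {\dfn linked} to $C$ if, for
general $(E,E')\in C\times C'$, at least two components of $D_E\cap D_{E'}$ are not
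contained in $C^\perp$. The condition on $(E,E')$ is constructible, so it is enough that it
hold on a Zariski dense set. By Proposition \ref{prop:pairs}, at a mild node no
curve is linked to itself.

\begin{Example}
  In the Grassmannian of lines in $\PP^3$, let $C$ and $C'$ be the two rulings of a
  smooth quadric. They are linked: two lines $E\in C$ and $E'\in C'$ meet, and a line $F$ meets both if it passes
  through their common point or lies in their common plane. A general line $F$
  meets the quadric twice, and each of the two points picks out a line from each
  ruling. So the monodromy group of $(C\cup C')\cap F^\perp$ is only the diagonal in $S_2\times S_2$.
\end{Example}

\begin{Theorem}\label{thm:uniform}
  Let $k$ be mild and let $C\subseteq Y$ be an irreducible curve. Then the
  monodromy group of $C\cap F^\perp$, for $F\in Y^\vee$, is the full symmetric group.

  More generally, let $C_1,\ldots,C_q$ be other irreducible curves in $Y$, none of them linked
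  to $C$. Then every permutation of $C\cap F^\perp$ is induced by a loop that acts
  trivially on each $C_i\cap F^\perp$.
\end{Theorem}

\begin{proof}
  A general $F^\perp$ meets each curve transversally, by Kleiman's theorem. We may
  assume that $C$ is not a line, so $n\geq2$. It is enough to find one loop
  that acts as a transposition on $C\cap F^\perp$ and trivially on the other sets.
  By Proposition \ref{prop:pairs}, its conjugates then give all the transpositions.

  Write $E(t)\in V$ for a local parametrization of the normalization of $C$, and
  $\dot E(t)$ for its derivative. For general $t$, let
  $\Lambda_t\subseteq Y^\vee$ be the scheme $E(t)=\dot E(t)=0$. Since $C$ is not a line,
  Proposition \ref{prop:sections}(3) shows that $\Lambda_t\not\subseteq C^\perp$.
  So we can choose a component $\cQ$ of
  $$ \{(t,F): F\in\Lambda_t\setminus C^\perp\} $$
  that dominates $C$. It has dimension $n-1$ and finite fibers over $Y^\vee$.
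  The closure of its image is therefore a hypersurface $\Delta$. We will show that a small loop
  around a general point of $\Delta$ has the desired effect.

  Near a general point of $\cQ$, we can regard $t$ as a holomorphic function $t(F)$ on $\Delta$.
  Trivialize ${\mathcal O}(1)$ locally, so that each $a\in V$ becomes a function on
  $Y^\vee$, and write $da$ for the differential of this function at $F$. The point $F$ is
  general in a component of the reduced scheme $\Lambda_t$. Hence
  $$ dE(t)\hbox{ and }d\dot E(t)\hbox{ are linearly independent.} \eqno{(*)} $$
  Differentiate the identity $\langle F,E(t(F))\rangle=0$ along $\Delta$. Since
  $\langle F,\dot E(t)\rangle=0$, we find that $dE(t)$ vanishes on the hyperplane
  $T_F\Delta\subseteq T_FY^\vee$.

  {\em The zero of $F$ at $t$ has order exactly $2$.} Otherwise we could
  differentiate $\langle F,\dot E(t(F))\rangle=0$ in the same way. Then
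  $d\dot E(t)$ would also vanish on $T_F\Delta$, contrary to $(*)$.

  {\em All other zeros of $F$ on the normalizations of $C,C_1,\ldots,C_q$ are simple.}
  A general $F\in\Delta$ vanishes identically on none of these curves, as that is a condition of
  codimension at least $2$. Suppose that it has a second multiple zero $t'$, on the normalization of one
  of the curves, say $C'$. We allow $C'=C$. After shrinking our open subset of
  $\Delta$, we may assume that $t'$ is holomorphic in $F$ and that
  $$ F\mapsto (E,E'):=\big(E(t),E'(t')\big)\in C\times C' $$
  has constant rank. We have $E\neq E'$, because $E$ is a general point of $C$ and so
  has only one preimage in all the normalizations together.

  The differentiation above shows that $dE'$ vanishes on $T_F\Delta$, just as $dE$ does.
  So these differentials are dependent, and $F$ is a singular point of
  $D_E\cap D_{E'}$. The fibers of our map thus lie in singular loci, which have
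  dimension at most $n-3$ by Proposition \ref{prop:sections}(2). As
  $\dim\Delta=n-1$, the map has rank $2$ and its fibers have dimension $n-3$. By
  Proposition \ref{prop:sections}(2) again, $F$ lies on two components of
  $D_E\cap D_{E'}$. Neither is contained in $C^\perp$, since $F\notin C^\perp$. This
  holds for a Zariski dense set of pairs $(E,E')$, so $C'$ is linked to $C$. That
  contradicts our hypothesis if $C'\neq C$, and Proposition \ref{prop:pairs} if $C'=C$.

  Finally, $dE(t)\neq0$ by $(*)$, so the incidence variety
  $\{\langle F,E(t)\rangle=0\}$ is smooth at $(t,F)$. Near this point it is a
  double cover of $Y^\vee$ branched along $\Delta$. A small loop around $\Delta$
  exchanges its two sheets and fixes all the simple zeros.
\end{proof}

\subsection{Combinatorics: tight sets of nodes}

From now on $Z\subseteq G/B$ is any irreducible closed subvariety, and the $d_k\geq0$
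have sum $\dim Z$. Let $S=\{k: d_k>0\}$. For $I\subseteq S$, put
$$ \pi_I:=(\pi_k)_{k\in I},\qquad Z_I:=\pi_I(Z),\qquad r(I):=\dim Z_I,\qquad d(I):=\sum_{k\in I}d_k. $$
The tuples of divisors at the nodes in $I$ form the variety
$\cB_I:=\prod_{k\in I}(Y_k^\vee)^{d_k}$. Let $\cX_I\subseteq Z_I\times\cB_I$ be the
set of pairs in which the point lies on all the divisors. It is a fiber bundle over $Z_I$ whose fibers
are products of Schubert divisors. So it is irreducible, of dimension
$\dim\cB_I+r(I)-d(I)$.

Fix a general $b\in\cB_S$, and let $\Sol\subseteq Z$ be the finite set of points lying on
all its divisors. We assume that $\Sol$ is not empty. Call $I\subseteq S$ {\dfn tight} if
$d(I)=r(I)$.

\begin{Lemma}\label{lem:lattice}
  We have $d(I)\leq r(I)$ for all $I\subseteq S$. The sets $\emptyset$ and $S$ are
  tight, and so are unions and intersections of tight sets.
\end{Lemma}

\begin{proof}
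  Since there are solutions, $\cX_I$ dominates $\cB_I$, and this gives the inequality. Also
  $r(S)\leq\dim Z=d(S)$. At a general point of $Z$, the number $r(I)$ is the dimension of
  the sum of the cotangent spaces pulled back from the $Y_k$, $k\in I$. So $r$ is
  submodular, and the zero set of the nonnegative submodular function $r-d$ is
  closed under union and intersection.
\end{proof}

These are the inequalities that govern the positivity of multidegrees \cite{CCLMZ}.
For $Z=X^u\cap X_w$, Chevalley's formula computes $r(I)$. It is the largest
number of steps $v\to vs_\beta$ in a saturated chain from $u$ to $w$ for which
$\beta$ involves some $\alpha_k$ with $k\in I$.

Each tight set $I$ defines a subproblem. Its solutions form the finite set
$\Sol_I\subseteq Z_I$ of points that lie on the divisors of $b$ at the nodes in $I$. Since
$\dim\cX_I=\dim\cB_I$, we may assume that $\Sol_I$ lies in any prescribed dense open
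subset of $Z_I$. We will impose the following hypothesis.
\begin{itemize}
\item[(H)] For every tight $I$, the general fiber of $Z\to Z_I$ is irreducible.
\end{itemize}
It implies that the general fiber of $Z_J\to Z_I$ is irreducible whenever
$I\subseteq J$ are tight. It also implies that $Z\to Z_S$ is birational, so we may identify
$\Sol$ with $\Sol_S$.

\begin{Lemma}\label{lem:richardson}
  Richardson varieties satisfy (H).
\end{Lemma}

\begin{proof}
  A Richardson variety $Z$ is normal \cite[Lemma 1]{BrionK}. Its projection to any
  partial flag variety satisfies $(\pi_I)_*{\mathcal O}_Z={\mathcal O}_{Z_I}$
  \cite[Theorem 4.5]{KLS}. So the general fiber is normal and connected.
\end{proof}

For each $k\in S$ there is a smallest tight set containing $k$. Group the
nodes of $S$ into {\dfn blocks} according to this set, and let $J_K$ denote the set
attached to the block $K$. Then $J_K^-:=J_K\setminus K$ is tight, being the union of the
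sets attached to its elements. Order the blocks by putting $K'<K$ when $K'\subseteq J_K^-$.

Let $\cA$ be the group of those permutations of $\Sol$ that preserve, for every
tight $I$, the partition into fibers of $\Sol\to\Sol_I$. The monodromy group of $\Sol$ is
clearly contained in $\cA$.

\begin{Theorem}\label{thm:blocks}
  Assume (H), and let $I,J$ be tight.
  \begin{enumerate}
  \item If $I\subseteq J$, then $\Sol_J\to\Sol_I$ is onto, with fibers of equal size.
  \item $\Sol_{I\cup J}=\Sol_I\times_{\Sol_{I\cap J}}\Sol_J$.
  \item Put $m_K:=|\Sol_{J_K}|/|\Sol_{J_K^-}|$ and $n_K:=|\Sol_{J_K^-}|$. Then
    $$ |\Sol|=\prod_K m_K,\qquad n_K=\prod_{K'<K}m_{K'},\qquad
    |\cA|\leq\prod_K (m_K!)^{n_K}. $$
  \end{enumerate}
\end{Theorem}

\begin{proof}
  The varieties $\cX_J$ and $\cX_I\times\cB_{J\setminus I}$ are irreducible and generically finite over
  $\cB_J$, and both dominate it. So the map from the first to the second is
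  dominant and generically finite, which gives (1).

  Over a general point of $Z_{I\cap J}$, the fiber of $Z_{I\cup J}$ is closed in the
  product of the fibers of $Z_I$ and $Z_J$. That product is irreducible by (H). The
  two have the same dimension, because all four sets are tight. So they are
  equal, which gives (2).

  List the blocks as $K_1,K_2,\ldots$, compatibly with their order. Then each
  $I_i:=K_1\cup\cdots\cup K_i$ is tight. For $K=K_i$, part (2) gives
  $$ \Sol_{I_i}=\Sol_{I_{i-1}}\times_{\Sol_{J_K^-}}\Sol_{J_K}. \eqno{(**)} $$
  This yields the formula for $|\Sol|$, and the same argument inside $J_K^-$ yields
  the formula for $n_K$. If an element of $\cA$ is trivial on $\Sol_{I_{i-1}}$, then its action on
  $\Sol_{I_i}$ is determined by its action on the $n_K$ fibers of
  $\Sol_{J_K}\to\Sol_{J_K^-}$. This gives the bound on $|\cA|$.
\end{proof}

By numbering the points in each of these fibers, we can identify $\Sol$ with
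$\prod_K\{1,\ldots,m_K\}$. The permutations that act on each coordinate $K$ by
an element of $S_{m_K}$, chosen as a function of the coordinates $K'<K$, all lie in $\cA$.
By the bound in (3) they exhaust it. So $\cA$ is the {\dfn generalized wreath product}
\cite{BPRS} of the groups $S_{m_K}$ over the poset of blocks. A chain gives an
iterated wreath product, and an antichain gives a direct product.

\subsection{From curves to blocks: the Galois group}

Before stating the main theorem we recall earlier work, most of which
concerns Grassmannians.

The modern study of Galois groups of enumerative problems began with Harris
\cite{Harris}. Vakil \cite{Vakil} used degenerations to show that many Schubert
problems have Galois groups containing the alternating group. He also recorded Derksen's
example of one that does not. Brooks, Mart\'\i n del Campo and Sottile \cite{BMS} proved that
the group always contains the alternating group for Grassmannians of lines. Sottile and
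White \cite{SW} proved double transitivity for several large families.

Simple problems were singled out by Leykin and Sottile \cite{LS}. They
computed many of their Galois groups numerically, and conjectured that on a Grassmannian
the group is always the full symmetric group. Liao and Rybnikov \cite{LR} obtain at least the
alternating group for a large class of them, from the action of the cactus
group on tableaux.

For other flag varieties, the literature known to us consists mainly of
examples and computations \cite{RSSS,BV}; see the survey \cite{SY}. The closest
analogue of our result is on a torus. There Esterov \cite{Esterov} proved that a
general sparse polynomial system has full symmetric Galois group if it is
reduced and irreducible. Irreducibility in his sense corresponds to having a single block.

Two lemmas will reduce the problem to Theorem \ref{thm:uniform}. The first says
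that two solutions are as general as the subproblems permit.

\begin{Lemma}\label{lem:agree}
  Assume (H). Let $J$ be tight, let $y,y'\in\Sol_J$, and put
  $I:=\{k\in J: y_k=y'_k\}$.
  \begin{enumerate}
  \item The set $I$ is tight.
  \item Let $k\in J\setminus I$ be mild, and let $W\subseteq Y_k$ be the image of the
    fiber of $Z_J\to Z_I$ that contains $y$ and $y'$. Then at most one component of
    $D_{y_k}\cap D_{y'_k}$ is not contained in $W^\perp$.
  \end{enumerate}
\end{Lemma}

\begin{proof}
  Choose a dense open $Z^\circ\subseteq Z_J$ on which, for every $I\subseteq J$, the
  fibers of the projection to $Z_I$ have dimension $r(J)-r(I)$. We may assume that
  $\Sol_J\subseteq Z^\circ$.

  Let $M_I\subseteq Z^\circ\times Z^\circ$ be the set of pairs
  that agree exactly at the nodes in $I$. It has dimension at most $2r(J)-r(I)$.
  By Proposition \ref{prop:sections}, the tuples of divisors passing through a given pair in $M_I$ have
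  codimension
  $$ d(I)+2\big(d(J)-d(I)\big)=2r(J)-d(I) $$
  in $\cB_J$. So for general $b$, no pair of solutions lies in a given constructible subset of $M_I$ of
  dimension less than $2r(J)-d(I)$.

  If $I$ is not tight, then $M_I$ itself is such a subset. This proves (1). If $I$ is tight, we claim that the
  pairs violating (2) form such a subset. The general fiber of $Z_J\to Z_I$ is
  irreducible, and so is its image $W$. By Proposition \ref{prop:pairs}, a general pair of
  points in this fiber does not violate (2). The pairs in $M_I$ over the remaining points of $Z_I$
  form a set of dimension less than $2r(J)-r(I)$.
\end{proof}

The second lemma produces the curves.

\begin{Lemma}\label{lem:curve}
  Assume (H). Let $K$ be a block and let $x\in\Sol_{J_K^-}$. Cut the fiber of
  $Z_{J_K}\to Z_{J_K^-}$ over $x$ by all but one of the divisors of $b$ at the nodes in
  $K$. The result is an irreducible curve, and it has nonconstant projection to each
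  $Y_k$, $k\in K$.
\end{Lemma}

\begin{proof}
  We impose the divisors one at a time. At each stage let $W\subseteq\prod_{k\in K}Y_k$ be
  the current intersection, and let $e(A)$ be the number of divisors still to be imposed at the
  nodes in $A$. We claim that $W$ is irreducible and that
  $$ \dim\pi_A(W)\geq e(A)+1\qquad\hbox{for all nonempty }A\subseteq K. $$
  When no divisors remain, this is the lemma.

  At the start $W$ is irreducible by (H), and
  $\dim\pi_A(W)=r(J_K^-\cup A)-r(J_K^-)$. For $A=K$ this is $d(K)=e(K)+1$. For
  other nonempty $A$ it exceeds $d(A)$, because $J_K^-\cup A$ is not tight.

  Now impose a general divisor at a node $l$ with $e(\{l\})\geq1$, and call the result $W'$. It is irreducible by
  Lemma \ref{lem:bertini}. It has codimension $1$ and meets any prescribed dense open subset of $W$, so
  $\dim\pi_A(W')\geq\dim\pi_A(W)-1$. This is enough when $l\in A$. It is also enough when
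  $l\notin A$ and $\dim\pi_A(W)=\dim\pi_{A\cup\{l\}}(W)$, since this dimension is then at least $e(A)+2$.
  In the remaining case, each fiber of $\pi_A|_W$ has a projective image of positive
  dimension in $Y_l$, which meets the divisor. So $\pi_A(W')=\pi_A(W)$.
\end{proof}

\begin{Theorem}\label{thm:main}
  Consider a simple Schubert problem on $G/B$ that has a solution. Assume that
  each block $K$ with $m_K>1$ contains a mild node; this is automatic if $G$ is simply laced.
  Then the Galois group is $\cA$, the generalized wreath product of the symmetric
  groups $S_{m_K}$ over the poset of blocks.

  The same holds for the monodromy group of $\Sol$ over $\cB_S$, for any irreducible
  $Z\subseteq G/B$ that satisfies (H).
\end{Theorem}

\begin{proof}
  By Lemma \ref{lem:richardson} it is enough to prove the second statement. Fix a
  block $K$ with $m_K>1$, and abbreviate $J=J_K$ and $J^-=J_K^-$. Choose a mild node
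  $k\in K$ and one of the divisors $F$ of $b$ at $k$. Hold all the other divisors fixed
  and general. We claim that moving $F$ induces every permutation of $\Sol_J$ that
  preserves each fiber of $\Sol_J\to\Sol_{J^-}$.

  For $x\in\Sol_{J^-}$, let $\Gamma_x\subseteq Z_J$ be the irreducible curve given by
  Lemma \ref{lem:curve} when $F$ is the omitted divisor. Let $C_x:=\pi_k(\Gamma_x)$.
  The fiber of $\Sol_J$ over $x$ consists of the points of $\Gamma_x$ that map into $F^\perp$.

  If two points of $\Sol_J$ agree at the node $k$, then they agree on a tight set
  containing $k$, by Lemma \ref{lem:agree}(1). That set contains $J$, so the two points are equal.
  Hence $\pi_k$ is injective on $\Sol_J$. It follows that the curves $C_x$ are distinct, and that $\pi_k$
  identifies the fiber over $x$ with $C_x\cap F^\perp$, compatibly with monodromy.

  Next we check that $C_{x'}$ is not linked to $C_x$ when $x'\neq x$. Suppose that it is. The pairs of distinct points in a
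  proper closed subset of $C_x\times C_{x'}$ lie on a set of divisors of dimension at most
  $1+(\dim Y_k-2)$. So for general $F$, and for solutions $y\in\Gamma_x$ and
  $y'\in\Gamma_{x'}$, the pair $(y_k,y'_k)$ is general in $C_x\times C_{x'}$. Two components of
  $D_{y_k}\cap D_{y'_k}$ are then not contained in $C_x^\perp$.

  The set $I$ of nodes where $y$ and $y'$ agree is tight and is not $J$, so $I\subseteq J^-$.
  Thus $\Gamma_x$ lies in the fiber of $Z_J\to Z_I$ through $y$. The variety $W$ of
  Lemma \ref{lem:agree}(2) therefore contains $C_x$, and $W^\perp\subseteq C_x^\perp$. So the two
  components are not contained in $W^\perp$, which contradicts that lemma.

  The claim now follows by applying Theorem \ref{thm:uniform} to each $C_x$ in turn.

  Finally, list the blocks as in the proof of Theorem \ref{thm:blocks}, and let $K=K_i$.
  Loops that move only $F$ act trivially on $\Sol_{I_{i-1}}$. By the claim and $(**)$, they
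  induce $(m_K!)^{n_K}$ distinct permutations of $\Sol_{I_i}$. So the monodromy group
  has order at least $\prod_K(m_K!)^{n_K}$. It is contained in $\cA$, so by
  Theorem \ref{thm:blocks}(3) it equals $\cA$.
\end{proof}

\begin{Corollary}
  Let $G$ be simply laced. The Galois group of a simple Schubert problem on $G/B$ is the
  full symmetric group if at most one block has $m_K>1$, and is imprimitive otherwise.
\end{Corollary}

\begin{proof}
  In the first case $\cA=\Sym(\Sol)$. In the second, let $K$ be minimal among the blocks with
  $m_K>1$. Then $\Sol\to\Sol_{J_K}$ gives an invariant partition into $m_K$ parts, and
  $1<m_K<|\Sol|$.
\end{proof}

\begin{Corollary}
  Let $k$ be a mild node. Every simple Schubert problem on $G/P_k$ has full symmetric
  Galois group. So does every Schubert problem on $G/P_k$ in which one condition is a
  divisor and the others cut out an irreducible curve.
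\end{Corollary}

\begin{proof}
  A simple problem on $G/P_k$ has at most one block. The second statement is
  Theorem \ref{thm:uniform}.
\end{proof}

For ordinary Grassmannians the first statement is the conjecture of \cite{LS}. On flag
varieties with several steps, the poset of blocks need not be built from chains and
antichains.

\begin{Example}
  Take $G=SL_{16}$ and
  $$ u=1\ 3\ 5\ 7\ 6\ 8\ 9\ 11\ 13\ 15\ 2\ 4\ 14\ 16\ 10\ 12,\qquad w=s_1s_3\cdots s_{15}\,u. $$
  Then $X^u\cap X_w\cong(\PP^1)^8$ is the orbit of $uB$ under the block diagonal subgroup $(SL_2)^8$.
  The projection $\pi_k$ remembers the $i$th factor exactly when just one of
  $2i-1,2i$ is among the first $k$ entries of $u$. So the nodes $4$, $6$, $10$ and $14$
  remember the sets of factors
  $$ \{1,2,3,4\},\qquad \{1,2\},\qquad \{1,2,5,6,7,8\},\qquad \{5,6\}. $$
  Impose two divisors at each of these nodes. Each node is then a block with $m_K=2$, and the
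  poset is the zigzag
  $$ \{4\}>\{6\}<\{10\}>\{14\}. $$
  There are $16$ solutions, and the Galois group has order $2^2\cdot2\cdot2^4\cdot2=256$.
\end{Example}

Two cases are not settled here. For a simple group of type $B$, $C$, $F$ or $G$, we do
not treat problems in which the one node that is not mild forms a block by itself with
$m_K>1$. This excludes, for example, the Lagrangian Grassmannian. At that node $h^2$ has a coefficient greater than
$1$, and Proposition \ref{prop:sections} fails. We also do not classify the Galois groups of
Schubert problems that are not simple. Theorem \ref{thm:main} gives a subgroup of the Galois
group whenever the conditions other than divisors cut out an irreducible variety satisfying (H).
It says nothing about problems with no divisor condition.

\end{document}
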